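\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{theorem}

\theoremstyle{plain}
{\theorembodyfont{\slshape}
  \newtheorem{thm}{Theorem}[section]
  \newtheorem{lem}[thm]{Lemma}
  \newtheorem{prop}[thm]{Proposition}
}
{\theorembodyfont{\rmfamily}
  \newtheorem{defn}[thm]{Definition}
}

\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill} $\Box$ \vspace{1ex}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
  {\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bf}}
\makeatother

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
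\newcommand{\E}{\mathcal{E}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ds}{\mathsf{D}}
\newcommand{\Ns}{\mathsf{N}}
\newcommand{\vp}{\varpi}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}

\title{Semistable reduction for covers of the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that every finite cover of the Fargues--Fontaine curve of an
  algebraically closed perfectoid field, ramified or not, has a semistable
  formal model. The genus of the special fiber is given by a Riemann--Hurwitz
  formula. Along the way we establish the stability and finiteness theorems of
  Grauert and Remmert for Gauss norms on Witt vectors.
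\end{abstract}

\section{Introduction}

\subsection{} \label{setup}

Let $F$ be an algebraically closed field of characteristic $p>0$, complete for
a nontrivial absolute value. We write $\oo$ for its valuation ring, $\m$ for
the maximal ideal, $k$ for the residue field, and $\Gamma:=\abs{F^\times}$.
The letter $\vp$ always stands for a nonzero element of $\m$. Let $A:=W(\oo)$,
with Teichm\"uller map $a\mapsto[a]$ and Frobenius $\varphi$, and set
\[
   Y:=\Spa(A,A)\setminus\{[\vp]=0\},\qquad Y^*:=Y\setminus\{p=0\},\qquad
   X:=Y^*/\varphi^{\ZZ}.
\]
The adic space $X$ is the {\em Fargues--Fontaine curve} (\cite{FF}, \cite{FS}).

We call an $A$-algebra $R$ {\em admissible} if, for some $\vp$, it is
$[\vp]$-adically complete and without $[\vp]$-torsion, $p\in[\vp]R$, and
$R/[\vp]$ is a finitely generated algebra over $A/(p,[\vp])=\oo/\vp$. We put
\[
   R_\eta:=R[1/[\vp]],\qquad \m R:=\bigcup_{a\in\m}[a]R,\qquad \bar R:=R/\m R.
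\]
Then $\bar R$ is a finitely generated $k$-algebra. A {\em model} of an adic
space $Z$ over $Y$ is a formal scheme $\Z$ over $A$ with generic fiber $Z$
which is locally of the form $\Spf R$, with $R$ admissible. Its {\em special
fiber} $\Z_s$ is glued from the schemes $\Spec\bar R$. The model is {\em
semistable} if $\Z_s$ is a reduced curve with at most nodes as singularities.
The same definitions apply to spaces over $X$, except that the action of $A$
is then given only locally, and up to a power of $\varphi$.

A {\em finite cover} is a finite locally free morphism $Z\to U$ of constant
degree $n\geq 1$ such that the preimage of every connected affinoid open of $U$
has a normal ring of functions. For instance, each finite extension of the
function field of the curve defines a finite cover of $X$.

\begin{thm} \label{mainthm}
  Let $U$ be the curve $X$, or a closed disk or closed annulus in $Y$ (see
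  \S\ref{charts}). Every finite cover $Z\to U$ extends to a finite morphism
  $\Z\to\U$ of semistable models which maps smooth points to smooth points and
  nodes to nodes.
\end{thm}

The Fargues--Fontaine curve of a finite extension of $\QQ_p$ is finite \'etale
over $X$, so its finite covers have semistable models too. The theorem
attaches to a cover of $X$ a finite graph and a finite collection of smooth
projective curves over $k$. These behave as if $X$ had genus one.

\begin{thm} \label{genusthm}
  Let $Z\to X$ be a connected finite cover, with ramification indices $e_z$,
  and let $\Z$ be the model constructed in the proof of Theorem \ref{mainthm}.
  Let $g$ be the first Betti number of the dual graph of $\Z_s$ plus the sum of
  the genera of its components. Then
  \[
        2g-2=\sum_{z}\,(e_z-1).
  \]
\end{thm}

\subsection{}

For curves over a valued field, semistable reduction is due to Deligne and
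Mumford (\cite{DM}). There are analytic proofs by van der Put (\cite{vdP}) and
by Bosch and L\"utkebohmert (\cite{BL85}), and valuation theoretic proofs by
Temkin (\cite{Temkin}) and by Arzdorf and Wewers (\cite{AW}). H\"ubner and
Temkin treat adic curves over affinoid fields of any rank (\cite{HT}). If
$\QQ_p$ is replaced by a local field of characteristic $p$, then $Y$ becomes
the open unit disk over $F$, and this theory applies. In our case it does not.
The curve $X$ is not of finite type over a field, the `constants' $[a]$ are not
closed under addition, and $p$ is a nonconstant function.

Nevertheless $Y$ is known to resemble a rigid analytic curve. Fargues and
Fontaine described its classical points (\cite{FF}). Kedlaya classified its
Berkovich points (\cite{KedlayaWitt}), proved that its affinoid rings are
strongly noetherian, and proposed to carry the analogy with one-dimensional
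affinoids further (\cite{KedlayaNoeth}, Remark 8.10). Wear established the
properties listed there, including regularity and excellence (\cite{Wear}).
These results leave open whether the reduction theory of curves carries over as
well. We have not seen this question stated as a conjecture, and we know of no
earlier answer to it. In particular, it seems not to have been known that the
normalization of a model in a finite cover is again a model.

\subsection{}

The proof runs as follows. The base $U$ has many semistable models, built from
disks and annuli. Their normalizations in $Z$ are finite and have reduced
special fiber (Theorem \ref{finitethm}). This follows from a stability theorem
(Theorem \ref{stabthm}), of which the simplest case is:

\vspace{1ex}\noindent
{\bf Theorem:} {\sl Let $r\in\Gamma$, $r<1$, and let $K$ be the completion of
$\Frac(A)$ for the norm $\abs{\sum[a_i]p^i}=\max\abs{a_i}r^i$. Then the degree
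of every finite extension of $K$ is equal to its residue degree.}

\vspace{1ex}\noindent
Since wild inertia groups are $p$-groups, it suffices to consider an equation
$y^p=f$. Witt vectors behave like power series over $F$ only up to a fixed
relative error. This precision turns out to be enough, provided that $f$ is
first moved close to an optimal representative of its class modulo $p$th
powers.

If no model of $U$ had a semistable normalization, there would be a decreasing
sequence of disks over which the same holds. Its limit is a point of one of
Berkovich's four types, and we rule out each type. For types 1 and 2 we compute
the normalization near the limit. For types 3 and 4 we pass to a large field
$F'\supset F$, over which the limit point becomes a circle or a disk. The
automorphisms of $F'/F$ permute the residue classes of this circle or disk
transitively. Hence the curves lying over it are copies of $\Gm$ or $\AA^1$,
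and they can be contracted.

\subsection{}

Several ingredients are adapted from the theory over a field. The technique of
modifying only the model of the base, and of sorting a chain of disks by the
type of its limit, is used in \cite{AW}. The classical stability and finiteness
theorems are due to Grauert and Remmert (\cite{GR}). The reduction to degree
$p$ and the use of bases closed under Frobenius follow Kuhlmann
(\cite{Kuhlmann}); see also \cite{Temkin}, \S 6, and \cite{Matignon}. Lemma
\ref{admlem} is a variant of facts from \cite{BL93}, and Proposition
\ref{localprop} (2) is the analog of \cite{BL85}, Lemma 2.4. Passing to a
maximally complete field is a familiar step in the analytic proofs. The count
of zeroes of the discriminant in \S\ref{genus} is modeled on Kato's local
Riemann--Hurwitz formula (\cite{Kato}).

The facts about $Y$ that we take from the literature are listed in
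\S\ref{points}. We do not consider perfectoid fields which are not
algebraically closed.

\section{Models of covers}

\subsection{} \label{admissible}

We fix a section $k\to\oo$ of the residue map. We say that an $A$-module $M$ is
{\em torsion free} if it has no $[\vp]$-torsion, and we define $M_\eta$, $\m M$
and the {\em reduction} $\bar M$ as in \S\ref{setup}. A short exact sequence
whose last term is torsion free stays exact modulo $[\vp]$, and hence after
reduction. An element of an admissible algebra is a unit if its reduction is.

\begin{lem} \label{admlem}
  Let $R$ be admissible.
  \begin{enumerate}
  \item For $\abs\vp$ close to $1$ there is an isomorphism of
    $\oo/\vp$-algebras $(\oo/\vp)\otimes_k\bar R\cong R/[\vp]$ which lifts the
    identity of $\bar R$.
  \item Every finite torsion free $R$-module $M$ is finitely presented and
    complete.
  \item Every nonzero $f\in R_\eta$ is of the form $[c]g$, with $c\in
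    F^\times$, $g\in R$ and $\bar g\neq0$. We set $\abs f_R:=\abs c$.
  \item If $\bar R$ is reduced, then $R$ is integrally closed in $R_\eta$.
  \end{enumerate}
\end{lem}

\proof Let $M$ be as in (ii). Write $R/[\vp]$ as a quotient of a polynomial
ring $P=(\oo/\vp)[T]$ in finitely many variables, and write $M/[\vp]=P^m/N$.
Choose finitely many generators of the kernel of $k[T]^m\to\bar M$, and lift
them to $N$. These lifts differ from the lifts given by the section $k\to\oo$
in finitely many coefficients, by elements of $\m$. After increasing
$\abs\vp$ the two lifts agree, and we get a $P$-linear surjection
\[
     (\oo/\vp)\otimes_k\bar M\to M/[\vp].
\]
It is injective. Indeed, let $e_i\in M$ have linearly independent reductions,
and suppose that $\sum[c_i]e_i\in[\vp]M$ with
$\abs{c_1}=\max\abs{c_i}>\abs\vp$. Division by $[c_1]$ then gives a nontrivial
relation in $\bar M$. Taking $M=R$ and $m=1$ we obtain (i).

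We also see that $M/[\vp]$ is finitely presented. So if $M=R^m/N'$, then
$N'/[\vp]N'$ is finitely generated. As $R$ is complete and $N'$ is separated,
$N'$ is finitely generated and complete. Since
$N'\cap[\vp]^jR^m=[\vp]^jN'$, it is closed in $R^m$. This proves (ii).

For (iii) we may assume that $f\in R\setminus[\vp]R$. By (i) we have
$f\equiv\sum[c_i]e_i$ modulo $[\vp]$, with $\bar e_i$ linearly independent, and
we take for $c$ the largest of the $c_i$. Finally, if $[c]g$ is integral over
$R$ and $\abs c>1$, then $\bar g$ is nilpotent. This proves (iv).
\Endproof

By (ii), finite torsion free algebras over $R$ are admissible. For $h\in R$ the
completed localization $R\langle1/h\rangle$ is admissible, with reduction
$\bar R[1/\bar h]$. Completing a finite presentation shows that $M\otimes_R
R\langle1/h\rangle$ is the completion of $M[1/h]$. In particular, it is torsion
free.

\subsection{} \label{points}

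An element $\xi\in A$ is {\em primitive} if its image in $W(k)$ generates
$pW(k)$. Equivalently, $\xi=[c]+pg$ with $c\in\m$ and $g\in A^\times$. We use
the following facts; see \cite{FF}, Chapter 2, \cite{KedlayaNoeth}, Theorem
7.11, and \cite{FS}, \S II.1.

\begin{itemize}
\item[(F1)] If $\xi$ is primitive, then $A/\xi$ is the valuation ring of a
  complete algebraically closed field $C_\xi$ with tilt $F$. The map $F\to
  C_\xi$, $a\mapsto[a]$, is surjective and preserves absolute values.
  Conversely, if $C$ is a complete algebraically closed field with tilt $F$,
  then the kernel of Fontaine's map $\theta:A\to C$ is generated by a primitive
  element. The points of $Y$ given by the ideals $(\xi)$ are called {\em
  classical}.
\item[(F2)] The structure presheaf of $Y$ is a sheaf. If $V\subset Y$ is a
  connected affinoid open, then $\OO(V)$ is a principal ideal domain. Its
  maximal ideals are the ideals $(\xi)$, for the classical points $\xi$ of $V$,
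  and the residue fields are the $C_\xi$.
\end{itemize}

Let $\xi,\xi'$ be primitive. By (F1) we can write
\begin{equation} \label{xieq}
     \xi'=[c]+g\xi,\qquad c\in\m,\quad g\in A.
\end{equation}
Passing to $W(k)$ shows that $g$ is a unit. Set $d(\xi,\xi'):=\abs c$. For
$a\in\m$ we have $d(\xi,\xi')\leq\abs a$ if and only if
$(\xi,[a])=(\xi',[a])$. Hence $d$ is an ultrametric on the set of classical
points. It is complete: by \eqref{xieq}, a Cauchy sequence has generators with
$\xi_{i+1}-\xi_i\in[c_i]A$ and $c_i\to0$, and these converge to a primitive
element.

\subsection{} \label{charts}

Let $\xi$ be primitive, and let $r'=\abs b\leq r=\abs a<1$ be elements of
$\Gamma$. We define the {\em disk} and the {\em annulus}
\[
   \Ds(\xi,r):=\{\abs\xi\leq\abs{[a]}\},\qquad
   \Ns(\xi;r',r):=\{\abs{[b]}\leq\abs\xi\leq\abs{[a]}\}
\]
in $Y$. If $r'=r$ we speak of a {\em circle} instead of an annulus. A disk does
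not change if $\xi$ is replaced by another of its classical points. Disks and
annuli are the generic fibers of
\[
   A\langle u\rangle/([a]u-\xi)\qquad\text{and}\qquad
   A\langle u,v\rangle/([a]u-\xi,\;uv-[b/a]),
\]
where the brackets denote $[\vp]$-adic completion. For $\abs\vp$ close to $1$,
the element $[a]u-\xi$ is a unit times $p$ modulo $[\vp]$. So $[\vp]$, followed
by the defining equations, is a regular sequence. It follows that both rings
are admissible. Their reductions are $k[u]$ and, if $r'<r$, $k[u,v]/(uv)$. We
use the same notation for a disk or an annulus and for this model of it. The
point $u=0$, resp.\ $u=v=0$, is the {\em origin}. In an annulus we call the
$u$-line the {\em outer} and the $v$-line the {\em inner} line.

A {\em chart} is a ring $R=R_0\langle1/h\rangle$, where $R_0$ is the ring of a
disk or of an annulus and $\bar h$ does not vanish at the origin. Every closed
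point of a chart has a neighborhood which is a chart with this point as its
origin. Indeed, the circle of radius $r$ is the open subset $u\neq0$ of the
disk $\Ds(\xi,r)$, and replacing $\xi$ by $\xi-[at]$ moves the origin to the
point $u=t$. By Lemma \ref{admlem} (iv) the generic fiber of a chart is
connected, so (F2) applies to $R_\eta$.

Let $x$ be an irreducible component of $\Spec\bar R$. Remove the other
component, if there is one. The norm of the resulting algebra is
multiplicative, and its restriction $\abs{\,\cdot\,}_x$ to $R_\eta$ is the {\em
Gauss norm} of $x$. If $x$ belongs to the circle of radius $r$, then
$\abs{\xi'}_x=\max(r,d(\xi,\xi'))$ by \eqref{xieq}. So by (F2) it really is a
norm. We have $\abs f_R=\max_x\abs f_x$. We write $K_x$ for the completion of
$\Frac(R)$ with respect to $\abs{\,\cdot\,}_x$. It has characteristic zero,
because $p$ is primitive.

Let $s\in\Gamma$ with $s<r$, resp.\ $r'<s<r$. We can glue the model
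$\Ns(\xi;s,r)$ to $\Ds(\xi,s)$, resp.\ to $\Ns(\xi;r',s)$, along the circle of
radius $s$. The result is a new model of $\Ds(\xi,r)$, resp.\ of
$\Ns(\xi;r',r)$, called the {\em subdivision} at $s$. It maps to the old model.
This map is an isomorphism away from the origin, and the fiber over the origin
is $\PP^1_k$. Therefore any model which is covered by charts can be subdivided
at any closed point.

A {\em standard model} of a disk or of an annulus is one obtained by finitely
many subdivisions. Now let $r^p=s_0<s_1<\dots<s_l=r$ be elements of $\Gamma$,
with $l\geq2$. The annuli $\Ns(p;s_{j-1},s_j)$ and their translates under
$\varphi$ glue to a model of $Y^*$. Its quotient by $\varphi$ is a model of
$X$ whose special fiber is a cycle of $l$ projective lines. A {\em standard
model} of $X$ is obtained from such a quotient by finitely many subdivisions.
All standard models are semistable.

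\subsection{} \label{normalization}

By a {\em cover} of a chart $R$ we mean an $R_\eta$-algebra $B$ which is free
of finite rank $n$ and has nonzero discriminant. A finite cover in the sense of
\S\ref{setup} induces a cover of each chart. We write $B^\circ$ for the
integral closure of $R$ in $B$, and $\bar B$ for the reduction of $B^\circ$.

\begin{thm} \label{finitethm}
  Let $B$ be a cover of a chart $R$.
  \begin{enumerate}
  \item The ring $B^\circ$ is finite over $R$. The scheme $\Spec\bar B$ is
    reduced, of pure dimension one, and has degree $n$ over each component of
    $\Spec\bar R$.
  \item The formation of $B^\circ$ commutes with the passage from $R$ to
    $R\langle1/h\rangle$.
  \item Let $F'/F$ be a complete algebraically closed extension with residue
    field $k$. Then $\bar B$ does not change under base change from $F$ to
    $F'$.
  \end{enumerate}
\end{thm}

This is proved in \S\ref{stability}. Given a finite cover $Z\to U$ and a
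standard model $\U$, the formal schemes $\Spf B^\circ$ therefore glue to a
model $\Z$ of $Z$ which is finite over $\U$. We call it the {\em normalization}
of $\U$ in $Z$.

\begin{defn}
  A smooth closed point of $\U_s$ is {\em good} if all points of $\Z_s$ above
  it are smooth. A node of $\U_s$ is {\em good} if every point above it is a
  node, with one branch above each of the two branches. A model is {\em good}
  if all its closed points are.
\end{defn}

As $\Z_s$ is reduced, all but finitely many points are good. Our aim is to find
a good standard model. The next proposition provides the local input. Its parts
are numbered according to Berkovich's types of points.

\begin{prop} \label{localprop}
  In the following statements $s$ and $s'$ range over $\Gamma$.
  \begin{itemize}
  \item[(1)] Given a finite cover of $\Ds(\xi,r)$, the disk $\Ds(\xi,s)$ is
    good for all sufficiently small $s$.
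  \item[(2)] Consider a cover of a chart of $\Ns(\xi;r',r)$. For all $s<r$
    close to $r$, every point of the inner line of $\Ns(\xi;s,r)$, including
    the node, is good. For all $s>r'$ close to $r'$, the same holds for the
    outer line of $\Ns(\xi;r',s)$.
  \item[(3)] Consider a finite cover of $\Ns(\xi;r_1,r_2)$, and a real number
    $r\notin\Gamma$ with $r_1<r<r_2$. Then $\Ns(\xi;s',s)$ is good for all
    $s'<r<s$ close to $r$.
  \item[(4)] Let $\Ds_1\supset\Ds_2\supset\cdots$ be disks without a common
    classical point. Given a finite cover of $\Ds_1$, the disk $\Ds_i$ is good
    for all large $i$.
  \end{itemize}
\end{prop}

Parts (1) and (2) are proved in \S\ref{rational}, Parts (3) and (4) in
\S\ref{irrational}.

\subsection{} \label{mainproof}

We now deduce Theorem \ref{mainthm} from these two results. Fix a finite cover
$Z\to U$; if $U=X$ we also pull it back to $Y^*$. We consider only disks over
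which the cover is defined, and call such a disk {\em resolvable} if it has a
good standard model.

Let $t$ be a smooth closed point of a standard model. By Proposition
\ref{localprop} (2) there is a subdivision at $t$ whose new node is good. The
rest of the fiber over $t$ is the special fiber of a disk $\Ds_t$. Therefore:
\begin{itemize}
\item[$(*)$] If $\Ds_t$ is resolvable, then finitely many subdivisions above
  $t$ make all points above $t$ good. They do not affect any other point.
\end{itemize}

\begin{lem} \label{disklem}
  Every disk is resolvable.
\end{lem}

\proof Applying $(*)$ to the finitely many points which are not good, we see
that a nonresolvable disk contains a strictly smaller nonresolvable disk.
Suppose that $\Ds_1$ is not resolvable. Given $\Ds_i$, let $\rho_i$ be the
infimum of the radii of the nonresolvable disks in $\Ds_i$, and choose a
nonresolvable disk $\Ds_{i+1}\subsetneq\Ds_i$ of radius at most $\rho_i+1/i$.
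Let $r_i$ be the radius of $\Ds_i$, and $r:=\lim r_i$. A nonresolvable disk
contained in all the $\Ds_i$ would have radius exactly $r$, and so could not
contain a smaller one. Hence every disk contained in all the $\Ds_i$ is
resolvable.

By Proposition \ref{localprop} (4), the $\Ds_i$ have a common classical point
$\xi$, so that $\Ds_i=\Ds(\xi,r_i)$. By Part (1) we have $r>0$. If $r\in\Gamma$
we put $s:=r$; otherwise we choose $s\in\Gamma$ slightly smaller than $r$.
Subdivide $\Ds_i$ at $s$, for a large $i$. By Part (2), resp.\ Part (3), all
points outside the disk $\Ds(\xi,s)$ are good. Since $\Ds(\xi,s)$ is
resolvable, so is $\Ds_i$. This is a contradiction.
\Endproof

\begin{lem} \label{annlem}
  Given a finite cover of $\Ns(\xi;r_1,r_2)$, there is a chain
  $r_1=s_0<\dots<s_l=r_2$ in $\Gamma$ such that the node of each
  $\Ns(\xi;s_{j-1},s_j)$ is good.
\end{lem}

\proof Let $S$ be the set of endpoints of all such chains which start at $r_1$
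and stay in $[r_1,r_2]$; we allow $l=0$. Put $r:=\sup S$. If $r\notin\Gamma$,
then Proposition \ref{localprop} (3) gives an element of $S$ larger than $r$.
So $r\in\Gamma$. The first half of Part (2) now shows that $r\in S$, and the
second half that $r=r_2$.
\Endproof

If $U$ is a disk, Theorem \ref{mainthm} is Lemma \ref{disklem}. If $U$ is an
annulus, Lemma \ref{annlem} gives a standard model all of whose nodes are good.
The same is true for $U=X$: choose $r^p<s<r$ in $\Gamma$, and apply the lemma
to $\Ns(p;r^p,s)$ and $\Ns(p;s,r)$. The remaining points which are not good are
smooth and finite in number. We remove them by $(*)$ and Lemma \ref{disklem}.
The result is a good standard model $\U$, and its normalization is the required
model of $Z$.
\Endproof

\section{The stability theorem} \label{stability}

\subsection{}

For a valued field $K$ we write $K^\circ$ for the valuation ring and $\bar K$
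for the residue field.

\begin{defn} \label{curvetype}
  A {\em field of curve type} is a complete valued field $K$ of characteristic
  zero, together with a homomorphism $A\to K^\circ$ such that
  $\abs{[a]}=\abs a$, with the following properties. The field $\bar K$ is a
  function field in one variable over $k$. For some $\vp$ we have
  $\abs p\leq\abs\vp$, and there is an isomorphism of $\oo/\vp$-algebras
  $(\oo/\vp)\otimes_k\bar K\cong K^\circ/[\vp]$ which lifts the identity of
  $\bar K$.
\end{defn}

The fields $K_x$ of \S\ref{charts} are of curve type. This follows from Lemma
\ref{admlem} (i), since $K_x^\circ/[\vp]$ is the local ring of $R/[\vp]$ at the
generic point of $x$. As in Lemma \ref{admlem} (iii), a field of curve type has
value group $\Gamma$. The {\em leading coefficient} of $g\in K^\times$ is the
residue of $g/[c]$, where $\abs c=\abs g$. It is well defined up to $k^\times$.

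\begin{thm} \label{stabthm}
  Let $K$ be a field of curve type. Then $[\bar L:\bar K]=[L:K]$ for every
  finite extension $L/K$.
\end{thm}

We need two lemmas.

\begin{lem} \label{extlem}
  If $K$ is of curve type and $[\bar L:\bar K]=[L:K]<\infty$, then $L$ is of
  curve type.
\end{lem}

\proof A basis of $\bar L/\bar K$ containing $1$ lifts to a basis of
$L^\circ$ over $K^\circ$ containing $1$. Modulo $[\vp]$, its structure constants
are finitely many elements of $(\oo/\vp)\otimes_k\bar K$. After increasing
$\abs\vp$ they lie in $1\otimes\bar K$. Then
$L^\circ/[\vp]\cong(\oo/\vp)\otimes_k\bar L$.
\Endproof

\begin{lem} \label{explem}
  Let $K$ and $\vp$ be as in Definition \ref{curvetype}, and put
  $\epsilon:=\abs\vp$. Every $g\in K$ can be written as a finite sum
  \begin{equation} \label{expeq}
       g=[c_0]+\sum_{i}\sum_{j\geq0}\,[c_{ij}]\,u_i^{p^j}+g',
  \end{equation}
  where $\abs{c_0},\abs{c_{ij}}\leq\abs g$, $\abs{g'}\leq\epsilon\abs g$, and
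  the residues of the $u_i\in K^\circ$ are $k$-linearly independent modulo
  $\bar K^p$.
\end{lem}

\proof We may assume that $\abs g=1$. Then the class of $g$ modulo $[\vp]$ lies
in $(\oo/\vp)\otimes_kV_0$, where $V_0\subset\bar K$ is the Riemann--Roch space
of some effective divisor $D$. Let $V_j$ be the Riemann--Roch space of
$\lfloor D/p^j\rfloor$. For large $j$ we have $V_j=k$. Starting from these $j$,
choose elements $\bar u_i\in V_0$ such that, for every $j$, those which lie in
$V_j$ form a basis of $V_j/(V_j\cap\bar K^p)$. Each element of $V_j$ is then a
linear combination of the $\bar u_i$ plus the $p$th power of an element of
$V_{j+1}$. Hence $V_0$ lies in the span of $1$ and the $\bar u_i^{p^j}$. Let
$u_i\in K^\circ$ be a lift of $1\otimes\bar u_i$.
\Endproof

\subsection{}

We prove Theorem \ref{stabthm}. Enlarging $L$, we may assume that $L/K$ is
Galois and that $L$ contains a primitive $p$th root of unity $\zeta$. The
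maximal tame subextension contains $\zeta$. It has no defect, and $\Gamma$ is
divisible, so its degree equals its residue degree. The rest of the extension
is a tower of cyclic extensions of degree $p$. By Lemma \ref{extlem} and
induction we are reduced to the case
\[
      \zeta\in K,\qquad L=K(f^{1/p}),\qquad f\in K\setminus K^p.
\]
We assume that $\bar L=\bar K$ and derive a contradiction.

Set $\lambda:=\zeta-1$ and $\rho_0:=\abs\lambda^p=\abs p^{p/(p-1)}$. Since
$p/\lambda^{p-1}\equiv-1$ modulo $\lambda$, we have
\begin{equation} \label{ASeq}
    (1+\lambda T)^p=1+\lambda^p\big(T^p-T+\lambda\,q(T)\big),
\end{equation}
where $q\in\ZZ_p[\zeta][T]$ has degree less than $p$. Call $g\in K$ a {\em
representative} if $\abs g<1$ and $1+g\in f\cdot(K^\times)^p$. Representatives
exist: we may assume that $\abs f=1$, and then $\bar f\in\bar L^p=\bar K^p$.
Every representative $g$ has the following two properties.
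\begin{itemize}
\item[(a)] $\abs g>\rho_0$.
\item[(b)] The leading coefficient of $g$ lies in $\bar K^p$.
\end{itemize}
Indeed, if $\abs g\leq\rho_0$, then by \eqref{ASeq} the equation
$(1+\lambda T)^p=1+g$ reduces to an Artin--Schreier equation. It has a root in
$\bar L=\bar K$, so $f\in K^p$ by Hensel's lemma. This proves (a). Now write
$1+g=(1+z)^p$ with $z\in L$. By (a) we have $\abs z>\abs\lambda$, and therefore
$\abs{g-z^p}\leq\abs{pz}<\abs z^p$. This proves (b).

Let $\rho\geq\rho_0$ be the infimum of $\abs g$ over all representatives.

Suppose first that $\rho>\rho_0$. Then $\abs p\rho^{1/p}<\rho$. So there is a
representative $g$ with
\[
     \epsilon\abs g<\rho,\qquad \abs p\,\abs g^{1/p}<\rho.
\]
Expand $g$ as in \eqref{expeq}, and put
\[
   h:=[c_0^{1/p}]+\sum_i\sum_{j\geq1}\,[c_{ij}^{1/p}]\,u_i^{p^{j-1}},\qquad
   g_0:=\sum_i\,[c_{i0}]\,u_i.
\]
The mixed terms in the expansion of $(1+h)^p$ have absolute value at most
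$\abs p\abs g^{1/p}$. Hence $1+g=(1+h)^p+g_0+g''$ with $\abs{g''}<\rho$. Then
$g_1:=(g_0+g'')/(1+h)^p$ is a representative, so that $\abs{g_1}\geq\rho$. It
follows that $g_1$ has the same leading coefficient as $g_0$. This is a
nontrivial linear combination of the $\bar u_i$, contradicting (b).

Now suppose that $\rho=\rho_0$. Choose $M>1$ with $\epsilon M<1$ and
$\abs\lambda M^2<1$, and consider the map
\[
   \psi:\{\,g\in K\mid\abs g\leq M\,\}\to K^\times/(K^\times)^p,\qquad
   g\mapsto1+\lambda^pg.
\]
By \eqref{ASeq} and Hensel's lemma, $\psi(g)=1$ if $\abs g<1$. Since
$\abs\lambda^pM^2<1$, it follows that $\psi$ is a homomorphism. By
\eqref{ASeq}, its kernel also contains $h^p-h$ whenever $\abs h^p\leq M$.
Finally, for $\abs c,\abs{c'}\leq M$ the addition law of Witt vectors gives
\[
     \abs{[c]\pm[c']-[c\pm c']}\leq\abs pM<1.
\]

As $\rho=\rho_0$, the class of $f$ is $\psi(g)$ for some $g$. Expand $g$ as in
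\eqref{expeq}. We can do the following without changing $\psi(g)$. We drop
$g'$. We drop $[c_0]$, because $c_0=c^p-c$ for some $c\in F$ with
$\abs c^p\leq M$. We replace each term $[c_{ij}]u_i^{p^j}$ by
$[c_{ij}^{1/p^j}]u_i$, and we collect the terms with the same $i$. Thus we may
assume that $g=\sum_i[c_i]u_i$. Now $\lambda^pg$ is a representative. It is
nonzero by (a), and its leading coefficient is not a $p$th power. This
contradicts (b) and proves Theorem \ref{stabthm}.
\Endproof

\subsection{} \label{finiteproof}

We prove Theorem \ref{finitethm}. For each component $x$ of $\Spec\bar R$, the
algebra $L_x:=B\otimes K_x$ is a product of finite extensions of $K_x$. We
equip it with the maximum $\abs{\,\cdot\,}_x$ of their absolute values, and
write $\bar L_x$ for the product of their residue fields. By Theorem
\ref{stabthm}, $\bar L_x$ has dimension $n$ over $\bar K_x$. So every lift of a
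basis of $\bar L_x$ is an orthonormal basis of $L_x$. Considering
characteristic polynomials, we see that
\begin{equation} \label{Bcirceq}
     B^\circ=\{\,b\in B\mid\abs b_x\leq1\ \text{for all $x$}\,\}.
\end{equation}

Choose $w_x\in\{1,u,v\}$ of norm $1$ at $x$, and of norm less than $1$ at the
other component if there is one. The dual space of $L_x$ has an orthonormal
basis. By density, and after clearing denominators and scaling by
Teichm\"uller elements, we may assume that it consists of linear forms
$\ell_{x,i}:B\to R_\eta$. Multiplying them by a power of $w_x$, we may also
assume that they have norm at most $1$ at the other component. Together these
forms define an injective map $\ell:B\to R_\eta^m$, and
$B^\circ=\ell^{-1}(R^m)$ by \eqref{Bcirceq}. Thus $B^\circ$ is isomorphic to a
submodule of $R^m$ with torsion free quotient. By Lemma \ref{admlem} (ii) it is
finitely generated.

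By \eqref{Bcirceq}, $\bar B$ embeds into $\prod_x\bar L_x$. The same
approximation argument shows that $\bar B\otimes\bar K_x=\bar L_x$. This proves
(i). Part (ii) follows from Lemma \ref{admlem} (iv), because
$B^\circ\langle1/h\rangle$ is finite over $R\langle1/h\rangle$ and has reduced
reduction.

For (iii), let $R'$ be the chart over $F'$ defined by the same data as $R$, and
let $\Lambda$ be the image of $B^\circ\otimes_RR'$ in $B':=B\otimes_RR'$. Then
$\bar\Lambda$ is a quotient of $\bar B$. Since $\Lambda$ is finite over $R'$
and $\Lambda_\eta=B'$ has rank $n$, Nakayama's lemma shows that $\bar\Lambda$
has rank at least $n$ at each generic point of $\Spec\bar R$. By (i) we get
$\bar\Lambda=\bar B$. Hence $\Lambda=(B')^\circ$, by Lemma \ref{admlem} (iv).
\Endproof

\section{The rational case} \label{rational}

In this section we prove Parts (1) and (2) of Proposition \ref{localprop}. In
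both cases we exhibit a finite algebra with the correct generic fiber and with
reduced reduction. By Lemma \ref{admlem} (iv) it is then the normalization. For
$a\in F$ we fix a compatible system of rational powers $a^\mu$.

\subsection{}

We start with Part (1). Let $R$ be the ring of the disk, with coordinate $u$,
and let $R_a$ be the ring of the smaller disk with coordinate $u/[a]$. If
$\alpha\in R_\eta$ and $\mu>0$, then $[a^\mu]\alpha\in\m R_a$ for small
$\abs a$. If $u$ does not divide $\alpha$, then $\alpha=[c]+u\alpha'$ with
$c\neq0$, by (F1) and (F2). So $\alpha$ is a unit in $(R_a)_\eta$ for small
$\abs a$.

The ring $B$ is normal. Let $z_j$ be its maximal ideals above $(u)$, and $e_j$
their ramification indices. They all have residue field $C_\xi$. Accordingly,
$B/u^3B$ is the product of the rings $B/z_j^{3e_j}$. Choose a lift
$\beta_{j0}\in B$ of the $j$th idempotent. Choose $\tau_j\in B$ which is zero
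in the other factors and such that $\tau_j^{e_j}/u$ takes the value $1$ at
$z_j$. Set $\beta_{ji}:=\tau_j^i$ for $0<i<e_j$. The $\beta_{ji}$ form a basis
of $B/uB$. After shrinking the disk they form a basis of $B$.

Define the {\em weight} of $b\in B$ as $\min_j\ord_{z_j}(b)/e_j$. If $b$ has
weight greater than $\mu$, where $\mu<2$, then $b$ is an $R_\eta$-linear
combination of elements $u^l\beta_{ji}$ with $l+i/e_j>\mu$. Now let
\[
     \Lambda:=\bigoplus_{j,i}R_a\cdot\beta_{ji}/[a^{i/e_j}]
       \;\subset\; B\otimes(R_a)_\eta.
\]
For $b$ as above and small $\abs a$ we get $b/[a^\mu]\in\m\Lambda$.

Put $\mu:=i/e_j+i'/e_{j'}$. Up to an element of weight greater than $\mu$, the
product $\beta_{ji}\beta_{j'i'}$ is equal to
\[
  \begin{cases}
     0 & \text{if $j\neq j'$,}\\
     \beta_{j,i+i'} & \text{if $j=j'$ and $i+i'<e_j$,}\\
     u\,\beta_{j,i+i'-e_j} & \text{if $j=j'$ and $i+i'\geq e_j$.}
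  \end{cases}
\]
Also, $1-\sum_j\beta_{j0}$ has positive weight. So for small $\abs a$ the
module $\Lambda$ is a subalgebra, and $\bar\Lambda=\prod_jk[T_j]$, where
$u/[a]$ maps to $(T_j^{e_j})_j$. This is the ring of a smooth curve, and Part
(1) follows.

\subsection{}

We turn to Part (2). Let $R$ be a chart of an annulus, with $uv=[c]$, and let
$x$ be the $u$-line. For $\abs c<\abs a<1$ let $R_a$ be the part of the
subdivided chart on which $\abs u\geq\abs{[a]}$. It has the coordinates $u$ and
$w:=[a]/u$, and $v=[c/a]w$. We have to show that all points of the $w$-line are
good if $\abs a$ is close to $1$. The other half of (2) is obtained by
exchanging the letters $u$ and $v$ in what follows.

To {\em shrink} $R$ means to replace it by some $R_a$ and to remove finitely
many points other than the origin from the $u$-line. We are free to do this.

\begin{lem} \label{shrinklem}
  Let $g\in\Frac(R)$ be nonzero.
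  \begin{enumerate}
  \item After shrinking, $g$ is a unit in $R_\eta$.
  \item Assume that $\abs g_x\leq1$ and that the residue $\bar g(u)\in k(u)$
    has no pole at $u=0$. After shrinking, $g$ lies in $R$, and its reduction
    is $\bar g(u)$.
  \end{enumerate}
\end{lem}

\proof We first prove (ii) for $g\in R_\eta$. Then $\bar g(u)$ is regular on
$x$, so there is $g_0\in R$ with $\abs{g-g_0}_x<1$. For large $N$ the element
$u^N(g-g_0)$ has norm less than $1$ on both components, and so lies in $[b]R$
for some $b\in\m$. Hence $g-g_0\in[b/a^N]w^NR_a$, which is contained in
$\m R_a$ if $\abs a^N>\abs b$. Since $v\in\m R_a$, the reduction of $g_0$ in
$\bar R_a$ is $\bar g(u)$.

Any nonzero element of $R_\eta$ can be multiplied by some $[c']u^j$, $j\in\ZZ$,
so that it has norm $1$ at $x$ and its residue has neither a zero nor a pole at
$u=0$. By what we have shown, it is then a unit in $R$ after shrinking. This
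proves (i). The general case of (ii) follows by writing $g$ as a fraction with
such a denominator.
\Endproof

\subsection{}

By Theorem \ref{stabthm}, the integral closure of $k[u]_{(u)}$ in $\bar L_x$ is
free of rank $n$. Lift a basis containing $1$ to elements
$\beta_1=1,\beta_2,\ldots,\beta_n$ of $B\otimes\Frac(R)$. They form an
orthonormal basis of $L_x$, so Lemma \ref{shrinklem} (ii) applies to their
structure constants. After shrinking we may therefore assume that
$\Lambda:=\bigoplus R\beta_i$ is a subalgebra of $B$ with $\Lambda_\eta=B$, and
that
\[
       \bar\Lambda=S[v]/(uv),
\]
where $\Spec S$ is the normalization of the curve $x$ in $\bar L_x$.

Let $y\in\Spec S$ be a point above $u=0$, with ramification index $e$. Choose
$\bar h\in S$ such that $S_y:=S[1/\bar h]$ is the ring of a connected
neighborhood of $y$ on which $u=\bar\tau^e\bar\gamma$. Here $\bar\tau$
generates the ideal of $y$, and $\bar\gamma$ is a unit. Lift $\bar h$ to
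$h\in\Lambda$, and $\bar\tau,\bar\gamma$ to
$\tau,\gamma\in\Lambda\langle1/h\rangle$. Then
\[
      u-\tau^e\gamma\in[b]\,\Lambda\langle1/h\rangle
\]
for some $b\in\m$. Let $\max(\abs b,\abs c)<\abs a<1$, and put
$\Lambda_y:=(\Lambda\otimes_RR_a)\langle1/h\rangle$. In this ring we have
$[b]=uw[b/a]$. Hence $u=\tau^e\gamma'$, where $\gamma'$ is a unit with
reduction $\bar\gamma$. So $\tau$ is invertible on the generic fiber, and
\[
      \tau':=[a^{1/e}]/\tau\qquad\text{satisfies}\qquad (\tau')^e=\gamma'w.
\]

The subring $\Lambda':=\Lambda_y[\tau']$ of $(\Lambda_y)_\eta$ is thus finite
over $\Lambda_y$, and its reduction is a quotient of
$S_y[\tau']/(\bar\tau\tau')$. The latter is the ring of a reduced curve with
two smooth components which meet in one node. On the other hand,
$\Spec\bar\Lambda'$ maps onto $\Spec\bar\Lambda_y=\Spec S_y[w]/(uw)$, which has
two components of dimension one. It follows that
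\[
      \bar\Lambda'=S_y[\tau']/(\bar\tau\tau').
\]
By Lemma \ref{admlem} (iv), $\Lambda'$ is the integral closure of $\Lambda_y$
in its generic fiber. By the same lemma and Theorem \ref{finitethm}, so is
$(B\otimes_RR_a)^\circ\langle1/h\rangle$. Hence $\Spf\Lambda'$ is an open
subset of the normalization of $\Spf R_a$. As $y$ runs over the finitely many
points above $u=0$, these subsets cover the preimage of the $w$-line. This
proves Part (2).
\Endproof

\section{The irrational case} \label{irrational}

\subsection{}

To prove Parts (3) and (4) of Proposition \ref{localprop} we subdivide at a
circle which exists only over an extension of $F$. The next lemma allows us to
undo this subdivision.

\begin{lem} \label{contractlem}
  Let $R$ be the ring of a disk (resp.\ an annulus), and $B$ a cover of $R$.
  Let $\U'$ be a subdivision of $\Spf R$ with normalization $\Z'$, and let
  $E\subset\U'_s$ be the fiber over the origin. Assume that all points of $E$
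  are good, and that the preimage in $\Z'_s$ of the complement of the nodes in
  $E$ is a disjoint union of copies of $\AA^1$ (resp.\ $\Gm$). Then the origin
  of $\Spf R$ is good.
\end{lem}

\proof Write $\Z'_s=\Sigma\cup E'$, where $E'$ is the union of the components
above $E$ and $\Sigma$ is the union of the others. The curve $\Sigma$ is finite
over $\Spec\bar R$, hence affine. By assumption $E'$ is a disjoint union of
projective lines. Each of them has exactly one point above each node on $E$,
and it meets $\Sigma$ there transversally, at a smooth point of $\Sigma$.
Consider the exact sequence
\[
   0\to\OO_{\Z'_s}\to\OO_\Sigma\oplus\OO_{E'}\to\OO_{\Sigma\cap E'}\to0.
\]
It shows that $H^1(\Z'_s,\OO)=0$. It also shows that $\Spec H^0(\Z'_s,\OO)$ is
$\Sigma$ in the case of a disk. In the case of an annulus it is obtained from
$\Sigma$ by gluing, for each line in $E'$, the two points of intersection to a
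node. So it suffices to prove that $\bar B=H^0(\Z'_s,\OO)$.

Let $B_1$, $B_2$ and $B_{12}$ be the induced covers of the two pieces of $\U'$
and of their intersection. By the sheaf property and \eqref{Bcirceq}, the
sequence
\begin{equation} \label{cecheq}
     0\to B^\circ\to B_1^\circ\oplus B_2^\circ\to B_{12}^\circ
\end{equation}
is exact. Let $H$ be the cokernel of the last map, taken modulo $[\vp]$. Modulo
$[\vp]$, the rings of the two pieces are generated over $R$ by elements
$[a]/u$ and $u/[a]$, so $\U'$ becomes a closed subscheme of $\PP^1_{R/[\vp]}$.
Thus $H$ is the first cohomology group of a quasicoherent sheaf of finite type
on $\PP^1_{R/[\vp]}$. Such a sheaf is a quotient of a finite sum of line
bundles, so $H$ is a finite $R$-module. Now $\bar H=H^1(\Z'_s,\OO)=0$, and
Nakayama's lemma gives $H=0$. By completeness, the last map in \eqref{cecheq}
is surjective. Therefore \eqref{cecheq} stays exact after reduction.
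\Endproof

\subsection{} \label{homog}

Let $\Ds_i=\Ds(\xi_i,r_i)$ be a decreasing sequence of disks, and
$r:=\lim r_i$. We assume that we are in one of two cases.
\begin{itemize}
\item[(3)] All $\xi_i$ are equal to $\xi$, and $r>0$, $r\notin\Gamma$.
\item[(4)] The $\Ds_i$ have no common classical point.
\end{itemize}
In Case (4) we have $r>0$ as well, because the metric $d$ is complete. In both
cases $r_i>r$ for all $i$.

\begin{lem} \label{homlem}
  There is a complete algebraically closed extension $F'/F$, with residue field
  $k$ and value group $\RR_{>0}$, which has the following properties. In Case
  (4) the $\Ds_i$ have a common classical point $\xi'$ over $F'$. Define
  \[
     V:=\Ns(\xi;r,r)\ \ \text{in Case (3)},\qquad
     V:=\Ds(\xi',r)\ \ \text{in Case (4)},
  \]
  over $F'$. Then the group $G$ of isometric automorphisms of $F'/F$ preserves
  $V$ and acts transitively on its classical points.
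\end{lem}

\proof Let $R$ be the ring of $\Ds_1$. Call a multiplicative seminorm on
$R_\eta$ a {\em limit} if it is bounded by $1$ on $R$, satisfies
$\abs{[a]}=\abs a$, and satisfies $\abs\xi=r$ in Case (3), resp.\
$\abs{\xi_i}\leq r_i$ for all $i$ in Case (4). The Gauss norms of the $\Ds_i$
decrease, and their infimum is a limit.

We claim that for each nonzero $f\in R_\eta$ there are $c\in F^\times$ and
$j\geq0$ such that every limit satisfies
\[
      \abs{f-[c]\xi^j}<\abs{[c]\xi^j}.
\]
In Case (4) the factor $\xi^j$ is to be omitted. The claim is stable under
products, so by (F2) it suffices to check it for units and for primitive
elements. A unit of $R_\eta$ lies in $[c](1+\m R)$ for some $c$, because
$k[u]^\times=k^\times$. For a primitive element $f$ we use \eqref{xieq}. In
Case (3) we have $f=[c]+g\xi$ with $g$ a unit and $\abs c\neq r$. In Case (4)
we have $f=[c]+g\xi_i$ with $\abs c>r_i$, for $i$ large. This proves the claim.
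Consequently there is only one limit, it is a norm, and its residue field is
$k$.

Let $C$ be the completed algebraic closure of $\Frac(R)$ for this norm, and let
$F_1$ be its tilt. Then $F_1$ is algebraically closed, with residue field $k$.
The map $a\mapsto([a^{1/p^j}])_j$ is an isometric embedding of fields $F\to
F_1$. The map $A\to C$ factors as
\[
      A\to W(F_1^\circ)\stackrel{\theta}{\longrightarrow}C,
\]
as one checks on Teichm\"uller elements. By (F1), the kernel of $\theta$ is
generated by a primitive element $\xi'$.

Adjoin to $F_1$ independent variables $t_\alpha$ whose absolute values form a
basis of the $\QQ$-vector space $\RR_{>0}/\abs{F_1^\times}$. Let $F'$ be a
maximal immediate extension of an algebraic closure of $F_1(t_\alpha)$. It is
complete and algebraically closed, with residue field $k$ and value group
$\RR_{>0}$. The classical point $\xi'$ over $F'$ induces the limit norm on $A$.
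So it lies in all the $\Ds_i$, and in Case (3) it lies in $V$. In Case (4), the
classical points of $V$ are exactly the common classical points of the $\Ds_i$
over $F'$. In both cases it follows that $G$ preserves $V$.

Let $\xi''$ be any classical point of $V$. The seminorm which it induces on
$R_\eta$ is a limit. Hence $R_\eta\to C_{\xi''}$ extends to an isometric
embedding $C\to C_{\xi''}$. Its tilt is an isometric embedding
$\iota:F_1\to F'$ over $F$. Since $\theta$ is functorial, the primitive element
$W(\iota)(\xi')$ vanishes at $\xi''$, and so it generates the ideal $(\xi'')$.

It remains to extend $\iota$ to an element of $G$. We first extend it to an
isometric isomorphism $F_1(t_\alpha)\to\iota(F_1)(t_\alpha)$ which fixes the
$t_\alpha$, and then to an isometric isomorphism between the algebraic closures
of these two fields in $F'$. The field $F'$ is a maximal immediate extension of
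both. By Kaplansky's theorem (\cite{Kaplansky}, Theorem 5), the maximal
immediate extension of an algebraically closed valued field is unique up to
isomorphism over that field. This gives the required automorphism.
\Endproof

\subsection{}

We now prove Parts (3) and (4) of Proposition \ref{localprop}. For Part (3) we
apply Lemma \ref{homlem} to disks with center $\xi$ whose radii decrease to
$r$. In either case we pull the cover back to $F'$ and restrict it to $V$. The
special fiber of the normalization is a finite map of reduced curves
\[
       W\to V_s,
\]
where $V_s=\Gm$ in Case (3) and $V_s=\AA^1$ in Case (4). Since the cover is
defined over $F$, the group $G$ acts compatibly on $W$ and on $V_s$. The action
is $k$-linear, because $F$ and $F'$ have the same residue field. It is
transitive on $V_s(k)$, because every closed point is the specialization of a
classical point.

The image in $V_s$ of the singular locus of $W$ is finite and $G$-stable, hence
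empty. Let $W_0$ be a component of $W$. Its stabilizer has finite index in $G$,
so it induces infinitely many automorphisms of $V_s$, and therefore of $W_0$. A
smooth connected affine curve with infinitely many automorphisms is $\AA^1$ or
$\Gm$. In Case (3) we must have $W_0\cong\Gm$, since $W_0$ maps onto $\Gm$.

In Case (4) we claim that $W_0\cong\AA^1$. Otherwise the finite map
$W_0\to\AA^1$ is a Laurent polynomial $q(T)$ whose highest exponent $i$ is
positive and whose lowest exponent $j$ is negative. If $T\mapsto\gamma T$
induces an automorphism of $\AA^1$, then $q(\gamma T)=\alpha q(T)+\beta$, and
so $\gamma^i=\gamma^j$. This leaves finitely many $\gamma$. But the maps
$T\mapsto\gamma T$ have index two in the automorphism group of the curve $\Gm$,
and we have a contradiction.

Now work over $F'$. In Case (3), subdivide $\Ns(\xi;s',s)$ at $r$. In Case (4),
subdivide $\Ds_i=\Ds(\xi',r_i)$ at $r$. We have just seen that the points of
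$V_s$ are good. By Proposition \ref{localprop} (2), applied over $F'$, all
other points of the subdivision are good as soon as $s'$ and $s$, resp.\ $r_i$,
are close to $r$. By Lemma \ref{contractlem}, the model $\Ns(\xi;s',s)$, resp.\
$\Ds_i$, is then good over $F'$. By Theorem \ref{finitethm} (iii) it is good
over $F$. Proposition \ref{localprop} and Theorem \ref{mainthm} are now proved.
\Endproof

\section{The genus formula} \label{genus}

\subsection{}

Let $R$ be a chart with origin $t$. For an $\bar R$-module of finite length we
write $\ell_t$ for its length at $t$. For an $R_\eta$-module of finite length
we write $\ell_t$ for the sum of its lengths at the classical points which
specialize to $t$.

\begin{lem} \label{lengthlem}
  \begin{enumerate}
  \item Let $Q$ be a finite torsion free $R$-module such that $Q_\eta$ has
    finite length. Then $\ell_t(Q_\eta)=\ell_t(\bar Q)$.
  \item Let $f\in R_\eta$ be nonzero, with leading coefficient $f_x$ on the
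    component $x$. Then $\ell_t(R_\eta/f)=\sum_x\ord_t(f_x)$.
  \end{enumerate}
\end{lem}

\proof Intersect $Q$ with a composition series of $Q_\eta$. By Lemma
\ref{admlem} (ii), each graded piece is a nonzero finitely generated submodule
of some $C_\xi$. So it is isomorphic to $C_\xi^\circ$, and its reduction is
$k$, supported at the specialization of $\xi$. This proves (i).

Both sides of (ii) are additive in $f$ and vanish for $f=[a]$. If $\abs f_x=1$
for all $x$, then $\bar f$ is not a zero divisor, $R/f$ is torsion free, and
(ii) follows from (i). This settles the case of a disk. For an annulus with
$uv=[c]$, the formula is immediate for $f=u$. It also holds for $f=u-[a]$ with
$\abs c<\abs a<1$, where both sides are equal to $1$. Multiplying an arbitrary
$f$ by powers of such elements, we can make its two Gauss norms equal.
\Endproof

\subsection{}

We prove Theorem \ref{genusthm}. Let $\X$ be a good standard model of $X$, with
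normalization $\Z$. For a component $x\cong\PP^1$ of $\X_s$, let $W_x$ be the
smooth projective curve above it, and let $\E_x$ be the direct image of
$\OO_{W_x}$. This is a vector bundle of rank $n$ and degree
$\chi(\OO_{W_x})-n$. All orthonormal bases $b$ of $L_x$ have discriminants of
the same absolute value, say $\abs{c_x}$. The rule which assigns to the
reduction of $b$ the residue of $\disc(b)/[c_x]$ is a nonzero rational section
$d_x$ of $(\det\E_x)^{-2}$. Hence
\begin{equation} \label{degeq}
      \sum_{t\in x}\ord_t(d_x)=2n-2\chi(\OO_{W_x}).
\end{equation}

Let $t$ be a closed point of $\X_s$. Put $\delta_t:=1$ if $t$ is a node and
$\delta_t:=0$ otherwise. Let $\delta'_t$ be the number of nodes of $\Z_s$ above
$t$, and let $\nu_t$ be the sum of the numbers $e_z-1$ over all $z$ whose image
specializes to $t$. We claim that
\begin{equation} \label{localeq}
      \nu_t=\sum_{x\ni t}\ord_t(d_x)+2\delta'_t-2n\delta_t.
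\end{equation}

Let $R$ be a chart with origin $t$. Choose $b=(b_1,\ldots,b_n)$ in $B^\circ$
which reduces to a basis of $\bar L_x$ for each $x\ni t$. Then $b$ defines a
map $R^n\to B^\circ$ with injective reduction. By Lemma \ref{admlem} (iii), its
cokernel $Q$ is torsion free. The residue fields at the classical points of $X$
are algebraically closed of characteristic zero, so the discriminant of $B$ has
$\nu_t$ zeroes specializing to $t$. Lemma \ref{lengthlem} (i) gives
\[
     \ell_t(R_\eta/\disc(b))=\nu_t+2\ell_t(\bar Q).
\]
On the other hand, Lemma \ref{lengthlem} (ii) gives
\[
     \ell_t(R_\eta/\disc(b))=\sum_{x\ni t}\ord_t(d_x)+2m,
\]
where $m$ is the sum over $x\ni t$ of the lengths at $t$ of the cokernels of
$\bar b:\OO_x^n\to\E_x$. The quotient of $\bigoplus_x\E_x$ by $\bar R^n$ has
length $m+n\delta_t$ at $t$. Computing the same length by way of the
intermediate module $\bar B$, we find $m+n\delta_t=\ell_t(\bar Q)+\delta'_t$.
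These three equations yield \eqref{localeq}.

We sum \eqref{localeq} over all $t$ and use \eqref{degeq}. A standard model of
$X$ has as many nodes as components, so the terms $2n$ cancel. What remains is
\[
     \sum_z(e_z-1)=\sum_{W}(2g_W-2)+2\cdot\#\{\text{nodes of }\Z_s\},
\]
where $W$ runs over the irreducible components of $\Z_s$ and $g_W$ is the genus
of $W$. Since $Z$ is connected, so is $\Z_s$, and the right hand side equals
$2g-2$.
\Endproof

\begin{thebibliography}{99}

\bibitem{AW}
K.~Arzdorf and S.~Wewers.
\newblock Another proof of the Semistable Reduction Theorem.
\newblock arXiv:1211.4624, 2012.

\bibitem{BL85}
S.~Bosch and W.~L\"utkebohmert.
\newblock Stable reduction and uniformization of abelian varieties, I.
\newblock {\em Math.\ Ann.}, 270:349--379, 1985.

\bibitem{BL93}
S.~Bosch and W.~L\"utkebohmert.
\newblock Formal and rigid geometry, I. Rigid spaces.
\newblock {\em Math.\ Ann.}, 295:291--317, 1993.

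\bibitem{DM}
P.~Deligne and D.~Mumford.
\newblock The irreducibility of the space of curves of given genus.
\newblock {\em Publ.\ Math.\ IHES}, 36:75--109, 1969.

\bibitem{FF}
L.~Fargues and J.-M. Fontaine.
\newblock Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique.
\newblock {\em Ast\'erisque}, 406, 2018.

\bibitem{FS}
L.~Fargues and P.~Scholze.
\newblock Geometrization of the local Langlands correspondence.
\newblock arXiv:2102.13459, 2021.

\bibitem{GR}
H.~Grauert and R.~Remmert.
\newblock \"Uber die Methode der diskret bewerteten Ringe in der
  nicht-archimedischen Analysis.
\newblock {\em Invent.\ Math.}, 2:87--133, 1966.

\bibitem{HT}
K.~H\"ubner and M.~Temkin.
\newblock Adic curves: stable reduction, skeletons and metric structure.
\newblock arXiv:2406.07414, 2024.

\bibitem{Kaplansky}
I.~Kaplansky.
\newblock Maximal fields with valuations.
\newblock {\em Duke Math.\ J.}, 9:303--321, 1942.

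\bibitem{Kato}
K.~Kato.
\newblock Vanishing cycles, ramification of valuations, and class field theory.
\newblock {\em Duke Math.\ J.}, 55:629--659, 1987.

\bibitem{KedlayaWitt}
K.S. Kedlaya.
\newblock Nonarchimedean geometry of Witt vectors.
\newblock {\em Nagoya Math.\ J.}, 209:111--165, 2013.

\bibitem{KedlayaNoeth}
K.S. Kedlaya.
\newblock Noetherian properties of Fargues--Fontaine curves.
\newblock {\em Int.\ Math.\ Res.\ Not.}, 2016(8):2544--2567, 2016.

\bibitem{Kuhlmann}
F.-V. Kuhlmann.
\newblock Elimination of ramification I: the generalized stability theorem.
\newblock {\em Trans.\ Amer.\ Math.\ Soc.}, 362:5697--5727, 2010.

\bibitem{Matignon}
M.~Matignon.
\newblock Vers un algorithme pour la r\'eduction stable des rev\^etements
  $p$-cycliques de la droite projective sur un corps $p$-adique.
\newblock {\em Math.\ Ann.}, 325:323--354, 2003.

\bibitem{vdP}
M.~van~der Put.
\newblock Stable reductions of algebraic curves.
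\newblock {\em Indag.\ Math.}, 46:461--478, 1984.

\bibitem{Temkin}
M.~Temkin.
\newblock Stable modification of relative curves.
\newblock {\em J.\ Algebraic Geom.}, 19:603--677, 2010.

\bibitem{Wear}
P.~Wear.
\newblock Properties of extended Robba rings.
\newblock arXiv:1709.06221, 2017.

\end{thebibliography}

\end{document}
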